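\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ke}{{\mathcal E}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\kj}{{\mathcal J}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\red}{{\mathrm{red}}}
\newcommand{\standing}[1]{\medskip\begin{center}
  \fbox{\begin{minipage}{11.5cm}\smallskip #1\smallskip\end{minipage}}
  \end{center}\medskip}

\begin{document}
\parindent0cm

\title{Irreducible Severi Varieties on Arbitrary Surfaces}
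\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider the Severi variety of irreducible curves with $\delta$ nodes
  in a high multiple $L$ of an ample class on an arbitrary smooth complex
  projective surface. We prove that it is irreducible, and that its
  monodromy permutes the nodes in every possible way, for all $\delta$ up
  to $\frac{3}{16}L^2$ minus a term linear in the degree. This includes the
  whole range in which the nodes can be assigned at general points, and it
  goes beyond that range. No such statement holds for all surfaces with a
  constant larger than $\frac14$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We fix once and for all a smooth complex projective surface $S$ with
canonical class $K$, a very ample divisor $H$ with $d=H^2$, and an arbitrary
divisor $M$. We are interested in the linear systems of the divisors
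\[
  L=nH+M,\qquad n\geq 1.
\]
The multiples of any ample divisor fall into finitely many sequences of this
form.

The \emph{Severi variety} $V_\delta(L)\subset|L|$ parametrises the integral
curves which have exactly $\delta$ nodes and no other singularity. In order
to keep track of the nodes we use the incidence scheme
\[
  \ki_\delta=\big\{(C,p_1,\dots,p_\delta)\in|L|\times S^\delta\;\big|\;
  p_i \mbox{ distinct},\; C\mbox{ singular at each }p_i\big\}
\]
and its two projections
\[
  |L|\stackrel{\beta}{\longleftarrow}\ki_\delta
  \stackrel{\alpha}{\longrightarrow}S^\delta .
\]
The open subset $\tV_\delta(L)=\beta^{-1}\big(V_\delta(L)\big)$ parametrises
nodal curves with an ordering of their nodes. It is irreducible if and only
if $V_\delta(L)$ is irreducible and its monodromy on the nodes is the full
symmetric group.

The \emph{Severi problem} asks when $V_\delta(L)$ is irreducible. Harris
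solved it for the plane in \cite{Har86}. There are complete or nearly
complete answers for some other special surfaces, among them Hirzebruch
surfaces \cite{Tyo07} and the primitive classes of general abelian and $K3$
surfaces \cite{Zah22}, \cite{BL21}. On a surface of general type even
smoothness requires a bound on $\delta$. Chiantini and Sernesi \cite{CS97}
proved smoothness for such surfaces in $\pp^3$ under a bound with leading
term $\frac14L^2$.

The known irreducibility criteria which apply to surfaces of general type are
much weaker. The one of Ballico \cite{Bal19}, which improves on
\cite{Kem13}, holds on every surface. It requires $L$ to be
$(2\delta-1)$-spanned, so that $\delta$ can only grow linearly with $n$.
Keilen \cite{Kei03} obtained quadratic bounds $\delta<\gamma\cdot(L-K)^2$
under hypotheses on the N\'eron--Severi group, with a small constant $\gamma$
depending on $S$. For a $K3$ surface of Picard number one and large genus it
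is about $\frac{6}{121}$, and Ciliberto and Dedieu \cite{CD19} raised it to
$\frac18$ for the primitive class. All these criteria work by showing that
every component dominates $S^\delta$ via $\alpha$. This is only possible if
$3\delta\leq\dim|L|$, i.e.\ up to about $\frac16L^2$ nodes.

Some restriction on $\delta$ is needed, however large $n$ is.

\begin{example}\label{ex:cover}
  Suppose that $S$ carries a line bundle $\eta$ of order two, and let
  $L=2mH$ with $m\gg0$. Take general sections $s\in H^0(mH)$ and
  $t\in H^0(mH+\eta)$. On the \'etale double cover given by $\eta$ the
  equations $s=t$ and $s=-t$ define two smooth irreducible curves, which
  meet transversally and are exchanged by the involution. Thus $s^2=t^2$
  defines an integral curve in $|L|$ with $m^2d=\frac14L^2$ nodes, and $\eta$
  is trivial on its normalisation. The last property is locally constant on
  the Severi variety, and by Remark \ref{rem:more} it fails for some other
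  curve with the same number of nodes. Hence $V_\delta(L)$ is reducible for
  $\delta=\frac14L^2$.
\end{example}

We prove the following theorem, in which nothing is assumed about the Kodaira
dimension, the irregularity or the Picard group of $S$.

\begin{theorem}\label{thm:main}
  There is a constant $c=c(S,H,M)$ such that for
  \begin{equation}\label{eq:range}
    0\leq\delta\leq\tfrac{3}{16}\,L^2-c\cdot n
  \end{equation}
  the Severi variety $V_\delta(L)$ is non-empty, smooth and irreducible of
  dimension $\dim|L|-\delta$. Its monodromy on the nodes is the full
  symmetric group.
\end{theorem}

\begin{remark}\label{rem:limit}
  We do not determine the best possible constant. By Theorem \ref{thm:main}
  and Example \ref{ex:cover} the best one valid on all surfaces lies between
  $\frac3{16}$ and $\frac14$. Our proof stops at $\frac3{16}$ for a geometric
  reason. If $L=2D$, the double curves in $|L|$ with $\delta$ marked points
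  form a subvariety of $\ki_\delta$ of dimension about $\frac18L^2+\delta$.
  Beyond $\frac3{16}L^2$ this exceeds the dimension of the Severi variety.
\end{remark}

The proof is an induction on $n$, in which we let a curve in a given
component split off a hyperplane section. This strategy goes back to
\cite{Har86} and \cite{CH98}, and we count conditions as in the Horace method
\cite{Hir85}. On an arbitrary surface, however, the limit could have further
components, possibly multiple ones, and a count of genera does not exclude
them. We exclude them by controlling the limit of the \emph{nodes}. During
the degeneration at most $\frac1{16}L^2$ nodes move, and they stay on a fixed
smooth curve of degree less than $\frac12H\cdot L$. The limit scheme is then
curvilinear and meets curves of low degree in few points. These two
properties are open, and they suffice for a sharp dimension count.

To construct the degeneration we need that any $\frac1{22}L^2$ of the nodes
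are general points. We deduce this from Serre's construction and Bogomolov
instability, in the form given in \cite{BFS89} and \cite[Section 4]{CM09}.
For Severi varieties this technique was used in \cite{CS97}.

Let us record what the theorem says in the range where the nodes can be
assigned.

\begin{corollary}
  If $n\gg0$, then $V_\delta(L)$ is irreducible for every $\delta\geq 0$ with
  $3\delta\leq\dim|L|$. More generally, for fixed $\varepsilon>0$ and
  $n\gg0$ it is irreducible for all
  $\delta\leq(\frac38-\varepsilon)\dim|L|$.
\end{corollary}
\begin{proof}
  By Riemann--Roch $\dim|L|=\frac12L^2+O(n)$, so \eqref{eq:range} holds.
\end{proof}

Sections \ref{sec:families} and \ref{sec:curvilinear} contain the estimates
for families of curves and of curvilinear schemes. In Section
\ref{sec:vanishing} we prove the vanishing statement and the general position
of the nodes. Section \ref{sec:components} bounds the superfluous components
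of a limit curve. In Section \ref{sec:broken} we study the curves which
contain a hyperplane section, in Section \ref{sec:degeneration} we show that
every component specialises to them, and in Section \ref{sec:irreducible} we
carry out the induction.

\section{Families of Curves}\label{sec:families}

A \emph{curve} is an effective divisor $D$ on $S$, and $\deg D=H\cdot D$. If
$D$ is reduced, $\delta(D)$ is the sum of its local delta invariants
$\delta_p(D)$. This is the length of its \emph{conductor scheme}, the
subscheme of $S$ defined by the adjoint ideal. We will often use that
$D^2\leq(\deg D)^2/d$ by the Hodge Index Theorem, and that $D\cdot K$ and
$D\cdot M$ are $O(\deg D)$.

\standing{All constants implied in $O(\cdot)$ depend on $S$, $H$ and $M$
  only, and not on $c$. We assume \eqref{eq:range} with $c$ sufficiently
  large. In particular, $n$ is as large as we wish.}

Fix an integer $\gamma\geq1$ such that $\gamma H+K$ and $\gamma H-K$ are
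base-point-free, and set
\[
  \varphi(m)=\frac{m^2}{2d}+2\gamma m .
\]

We recall a standard fact (see \cite{DH88} and \cite[Section 3]{DS17}). Let
$C$ be the general member of an irreducible family of integral curves on $S$,
and let $\nu:\widetilde C\to C$ be its normalisation. Then the tangent
vectors to the family at $C$, viewed as sections of $\ko_C(C)$, vanish on the
conductor scheme. Hence the dimension of the family is at most
$h^0(\widetilde C,K_{\widetilde C}-\nu^*K)$. At a double point with equation
$y^2=x^{h+1}$ the tangent vectors even lie in the ideal
$\langle y,x^h\rangle$.

\begin{lemma}\label{lem:families}
  Let $R$ be the general member of an irreducible family $\mathcal R$ of
  reduced curves on $S$.
  \begin{enumerate}
  \item[(a)] $\dim\mathcal R\leq\varphi(\deg R)-\delta(R)$.
  \item[(b)] If $R$ is integral, $\deg R\leq\deg L$, and the geometric genus
    of $R$ is at least $\frac14dn^2$, then
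    $\dim\mathcal R\leq\frac12R\cdot(R-K)-\delta(R)+O(1)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (a) After a generically finite base change the components $R_i$ of $R$ move
  in separate families. If $R_i$ has geometric genus $g_i$, its family has
  dimension at most
  $h^0(K_{\widetilde R_i}+\gamma\nu^*H)=g_i-1+\gamma\deg R_i$. Now use that
  $\sum(g_i-1)=\frac12R\cdot(R+K)-\delta(R)$.

  (b) By Riemann--Roch
  \[
    h^0(K_{\widetilde R}-\nu^*K)=\tfrac12R\cdot(R-K)-\delta(R)+h^0(\nu^*K),
  \]
  and $h^0(\nu^*K)\leq h^0(\gamma\nu^*H)=:r+1$. The series $|\gamma\nu^*H|$
  is birational, so Castelnuovo's bound gives
  $\frac14dn^2\leq(\gamma\deg R)^2/(2r-2)$. Thus $r=O(1)$.
\end{proof}

In particular, more than $\varphi(m)$ general points of $S$ do not lie on a
curve of degree $m$.

\section{Curvilinear Schemes}\label{sec:curvilinear}

Let $Z\subset S$ be a curvilinear zero-dimensional scheme. At a point
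$p\in Z$ its ideal is $\langle y,x^{k_p}\rangle$ in suitable local
coordinates. For a curve $F$ we denote by $w_p(F)$ the order of its equation
for the weights $w(x)=1$ and $w(y)=k_p$. Equivalently, $w_p(F)$ is the least
intersection multiplicity at $p$ of $F$ with a smooth germ which contains
$Z$. The minimum is attained by $y=\lambda x^{k_p}$ for general $\lambda$. We
set
\[
  \omega(Z,F)=\sum_{p\in Z}\min\{w_p(F),2k_p\}.
\]
This number is subadditive in $F$, and it is at most $2\length(Z)$.

We say that a curve $C$ is \emph{double along} $Z$ if its equation lies in
$\kj_Z^2$, i.e.\ if $w_p(C)\geq2k_p$ for all $p\in Z$. The scheme defined by
$\kj_Z^2$ has length $3\length(Z)$, so this is a closed condition on pairs
$(C,Z)$ with $Z$ curvilinear.

\begin{lemma}\label{lem:double}
  Let $C$ be an integral curve which is double along $Z$.
  \begin{enumerate}
  \item[(a)] If the curve $D$ does not contain $C$, then
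    $2\length(Z\cap D)\leq C\cdot D$.
  \item[(b)] The conductor scheme of $C$ contains $Z$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Substituting $y=z^{k_p}$ we see that
  $k_p\cdot(C\cdot D)_p\geq w_p(C)\cdot w_p(D)$. Since $w_p(D)$ is at least
  the length of $Z\cap D$ at $p$, (a) follows. The divisorial valuation $w_p$
  has discrepancy $k_p$. An adjoint germ $g$ therefore satisfies
  $w_p(g)\geq w_p(C)-k_p\geq k_p$, which gives (b).
\end{proof}

Next we bound the number of parameters on which $Z$ can depend if the curve
is fixed.

\begin{lemma}\label{lem:local}
  Let $C=F+R$, where $R$ is reduced and has no component in common with $F$.
  Let $Z$ be the general member of an irreducible $\mu$-dimensional family of
  curvilinear schemes along which $C$ is double. Then:
  \begin{enumerate}
  \item[(a)] $\length(Z)+\mu\leq\omega(Z,F)+\delta(R)$.
  \item[(b)] $\length(Z)+3\mu\leq2\omega(Z,F)+\delta(R)$.
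  \item[(c)] If $w_p(F)\leq1$ for all $p\in Z$, then
    $\length(Z)+2\mu\leq\omega(Z,F)+\delta(R)$.
  \item[(d)] If $F=0$ and $\delta(R)=\length(Z)$, then all singular points of
    $R$ are double points.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Fix $p\in Z$ and write $k=k_p$ and $\omega_p=\min\{w_p(F),2k\}$. The part
  of $Z$ at $p$ is given by a chain of $k$ infinitely near points on a smooth
  germ. Suppose that exactly the first $r$ of them lie on the strict
  transforms of $R$, with multiplicities $m_1,\dots,m_r$. By Noether's
  formula
  \[
    m_1+\dots+m_r=w_p(R)\geq2k-\omega_p.
  \]

  If $r\geq1$, then $p$ lies in the finite set $\Sing(R)\cup(R\cap F)$. There
  are thus finitely many choices for the first $r$ points of the chain, and
  each later point depends on one parameter. If $r=0$, then $p\in F$, and
  each of the $k$ points depends on at most one parameter. With $\mu_p=k-r$
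  we get $\mu\leq\sum_p\mu_p$.

  We have $\delta_p(R)\geq\sum_i\binom{m_i}2$. For every integer $m$ both
  $\binom m2\geq m-1$ and $\binom m2\geq2m-3$ hold. Hence
  \begin{align}
    \delta_p(R)&\geq2k-\omega_p-r=k+\mu_p-\omega_p,\label{eq:loc1}\\
    \delta_p(R)&\geq4k-2\omega_p-3r=k+3\mu_p-2\omega_p.\label{eq:loc2}
  \end{align}
  Summation over $p$ gives (a) and (b). If $\omega_p\leq1$, then
  $\delta_p(R)\geq k+2\mu_p-\omega_p$ follows from \eqref{eq:loc1} for
  $\mu_p=0$ and from \eqref{eq:loc2} for $\mu_p\geq1$. This proves (c).

  In the situation of (d) all singular points of $R$ lie in $Z$ and
  \eqref{eq:loc1} is an equality. Thus $\binom{m_1}2=m_1-1$, and $m_1\leq2$.
\end{proof}

The following notion describes the control which we will keep over the limit
of the nodes.

\begin{definition}\label{def:spread}
  A curvilinear scheme $Z$ is \emph{spread} if
  \begin{equation}\label{eq:spread}
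    \omega(Z,F)\leq\min\big\{0.49\,n\deg F,\;\tfrac18L^2\big\}
    +2\varphi(\deg F_\red)
  \end{equation}
  for all curves $F$ with $\deg F\leq\deg L$ and $\deg F_\red\leq0.3\,nd$.
\end{definition}

\begin{lemma}\label{lem:open}
  The spread schemes form an open subset of $\Hilb^\delta(S)$ in the
  classical topology.
\end{lemma}
\begin{proof}
  We first show that $\omega$ is upper semicontinuous at a pair $(Z,F)$. Near
  $p\in Z$ a scheme $Z'$ close to $Z$ has an ideal
  $\langle y-\psi(x),P(x)\rangle$, where $\psi$ is close to $0$ and $P$ is a
  monic polynomial close to $x^{k_p}$. Fix a general $\lambda$. For a curve
  $F'$ close to $F$ consider the length of its intersection with the scheme
  \[
    y-\psi-\lambda P=P^2=0 .
  \]
  The sum of these lengths over $p\in Z$ is upper semicontinuous. It is at
  least $\omega(Z',F')$, and at $(Z,F)$ it equals $\omega(Z,F)$. This proves
  the semicontinuity of $\omega$.

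  Now consider all tuples $(F_1,F_2,\dots)$ of curves, possibly zero, such
  that $\sum\deg F_i\leq0.3\,nd$ and such that $F=\sum iF_i$ has degree at
  most $\deg L$. They form a compact space. Since $\varphi$ is increasing,
  $Z$ is spread if and only if \eqref{eq:spread} holds for all these tuples
  with $\sum\deg F_i$ in place of $\deg F_\red$. The right hand side is then
  locally constant, and the claim follows.
\end{proof}

\section{The Basic Vanishing}\label{sec:vanishing}

We start with the consequence of Bogomolov's theorem that we need (see
\cite[Proposition 1.4]{BFS89} and \cite[Section 4]{CM09}).

\begin{lemma}\label{lem:bogomolov}
  Let $N$ be ample and let $W$ be a zero-dimensional scheme with
  $4\length(W)<N^2$ and $h^1\big(\kj_W(K+N)\big)\neq0$. Then there is a curve
  $D\neq0$ such that $2\deg D<\deg N$ and
  $\length(W\cap D)\geq D\cdot(N-D)$.
\end{lemma}
\begin{proof}
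  Let $W'\subseteq W$ be minimal with $h^1\big(\kj_{W'}(K+N)\big)\neq0$. It
  is non-empty by Kodaira vanishing. Serre's construction gives a rank two
  bundle
  \[
    0\to\ko_S\to\ke\to\kj_{W'}(N)\to0
  \]
  with $c_1(\ke)^2>4c_2(\ke)$. By Bogomolov's theorem there is an exact
  sequence
  \[
    0\to\ko_S(N-D)\to\ke\to\kj_{W''}(D)\to0
  \]
  with $W''$ finite and $\deg(N-2D)>0$. As $\deg(N-D)>0$, the induced map
  $\ko_S(N-D)\to\kj_{W'}(N)$ is non-zero. We may thus take $D$ effective and
  containing $W'$. Finally, $\length(W')=c_2(\ke)\geq D\cdot(N-D)$.
\end{proof}

\begin{proposition}\label{prop:vanishing}
  Let $L'$ be $L$ or $L-H$. Let $C\in|L'|$ be integral and double along a
  curvilinear scheme $Z$ of length at most $\frac3{16}L^2$. Let
  $W\supseteq Z$ be a zero-dimensional scheme with
  $\length(W)-\length(Z)\leq\frac1{22}L^2$, and suppose that
  \[
    \length(W\cap D)-\length(Z\cap D)\leq\varphi(\deg D)+O(1)
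  \]
  for all curves $D$. Then $h^1\big(\kj_W(L')\big)=0$.
\end{proposition}
\begin{proof}
  Suppose not. Since $\frac3{16}+\frac1{22}<\frac14$, Lemma
  \ref{lem:bogomolov} applies with $N=L'-K$. Let $m=\deg D=xnd$. Then
  $0<x\leq\frac58$, the curve $D$ does not contain $C$, and
  \begin{equation}\label{eq:bog}
    \length(W\cap D)\geq dn^2(x-x^2)-O(m).
  \end{equation}

  If $x\leq0.32$, we use Lemma \ref{lem:double}(a) and the hypothesis to get
  \[
    \length(W\cap D)\leq dn^2\big(\tfrac12x+\tfrac12x^2\big)+O(m).
  \]
  The leading term here is smaller than the one in \eqref{eq:bog} by
  $\frac12nm(1-3x)\geq0.02\,nm$, which is a contradiction for large $n$.

  If $x\geq0.32$, we use instead
  \[
    \length(W\cap D)\leq
    dn^2\big(\min\{\tfrac12x,\tfrac3{16}\}+\tfrac1{22}\big)+O(n).
  \]
  On the interval $[0.32,\frac58]$ the function
  $x-x^2-\min\{\frac12x,\frac3{16}\}$ has the minimum $\frac3{64}$. As
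  $\frac3{64}>\frac1{22}$, this again contradicts \eqref{eq:bog}.
\end{proof}

Let $(C,p_1,\dots,p_\delta)\in\ki_\delta$, and let $W$ consist of the reduced
point $p_i$ if $C$ has a node there, and of its first infinitesimal
neighbourhood otherwise. Since the Hessian at a node is invertible, the
$3\delta$ equations of $\ki_\delta$ have independent differentials as soon as
$W$ imposes independent conditions on $|L|$. Thus
\begin{equation}\label{eq:smooth}
  h^1\big(\kj_W(L)\big)=0\quad\Longrightarrow\quad
  \ki_\delta\mbox{ is smooth of dimension }\dim|L|-\delta
\end{equation}
at this point. Proposition \ref{prop:vanishing} with $W=Z$ now shows that
$\tV_{\delta'}(L')$ and $V_{\delta'}(L')$ are empty or smooth of dimension
$\dim|L'|-\delta'$, for all $\delta'\leq\delta$ and both choices of $L'$.

We set $t=\lfloor\frac1{22}L^2\rfloor$.

\begin{proposition}\label{prop:general}
  Let $V$ be an irreducible component of $\tV_\delta(L)$. For every subset
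  $T\subseteq\{1,\dots,\delta\}$ with at most $t$ elements the projection
  $V\to S^T$ is dominant.
\end{proposition}
\begin{proof}
  We use induction on $\#T$. Let $(C,p_1,\dots,p_\delta)\in V$ be general and
  let $Z=\Sing(C)$. A section $g\in H^0\big(\kj_Z(L)\big)$ gives a tangent
  vector to $V$, and the velocity of $p_i$ corresponds to $-dg(p_i)$ under
  the Hessian of $C$ at $p_i$.

  If the projection is not dominant, there are therefore tangent vectors
  $\xi_i$ at the points $p_i$, $i\in T$, not all zero, such that in local
  trivialisations $\sum\xi_i(g)=0$ for all such $g$. As in Chandler's
  curvilinear lemma \cite{Cha01}, we enlarge $Z$ to a scheme $W$ by replacing
  $p_i$ with the scheme of length two in the direction $\xi_i$ whenever
  $\xi_i\neq0$. Then $h^1\big(\kj_W(L)\big)\neq0$.

  By induction any $\#T-1$ of the nodes are general points. So a curve $D$
  contains at most $\varphi(\deg D)+1$ of the points $p_i$ with $i\in T$.
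  Hence $W$ satisfies the hypotheses of Proposition \ref{prop:vanishing}, and
  we have a contradiction.
\end{proof}

\section{Superfluous Components}\label{sec:components}

We now show that in a large family of curves which are double along spread
schemes, the general curve is integral up to a part of bounded degree.

\begin{proposition}\label{prop:components}
  Let $Y\subset|L|\times\Hilb^\delta(S)$ be an irreducible locally closed set
  of pairs $(C,Z)$ such that $Z$ is curvilinear and $C$ is double along $Z$.
  Suppose that
  \[
    \dim Y\geq\dim|L|-\delta-2nd .
  \]
  Let $(C,Z)\in Y$ be a general point, assume that $Z$ is spread, and let
  $\mu$ be the dimension of the fibre of $Y\to|L|$ through it.

  Then $C=F+C'$, where $C'$ is integral and not contained in $F$,
  $\deg F=O(1)$, and
  \begin{equation}\label{eq:sharp}
    \dim Y\leq\dim|L|-n\deg F-\delta(C')+\mu+O(1).
  \end{equation}
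\end{proposition}
\begin{proof}
  Consider any decomposition $C=F+R$ as in Lemma \ref{lem:local}, and write
  $\deg F=xnd$ and $\deg F_\red=ynd$. Lemma \ref{lem:families}(a), applied to
  $F_\red$ and to $R$, gives
  \begin{equation}\label{eq:rough}
    \dim Y\leq\tfrac12dn^2\big(y^2+(1-x)^2\big)-\delta(R)+\mu+O(n).
  \end{equation}
  We have $\dim|L|=\frac12dn^2+O(n)$. Lemma \ref{lem:local}(a) and the lower
  bound for $\dim Y$ therefore imply
  \begin{equation}\label{eq:lower}
    \omega(Z,F)\geq dn^2\big(x-\tfrac12x^2-\tfrac12y^2\big)-O(n).
  \end{equation}
  On the other hand, if $y\leq0.3$, then \eqref{eq:spread} reads
  \begin{equation}\label{eq:upper}
    \omega(Z,F)\leq dn^2\big(\min\{0.49\,x,\tfrac18\}+y^2\big)+O(n).
  \end{equation}

  \textbf{1st Step:} \emph{The multiple part of $C$ has bounded degree.}

  Let $F$ be the sum of the multiple components of $C$, with their
  multiplicities. Then $y\leq\frac12x$ and $x\leq1+O(\frac1n)$.

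  If $x\geq\frac35$, then $x-\frac58x^2\geq\frac38-O(\frac1n)$, and
  \eqref{eq:lower} gives
  \[
    2\delta\geq\omega(Z,F)\geq\tfrac38L^2-O(n).
  \]
  For large $c$ this contradicts \eqref{eq:range}.

  Hence $x\leq\frac35$ and $y\leq0.3$. Now \eqref{eq:lower} and
  \eqref{eq:upper} give
  \[
    x-\tfrac78x^2-\min\{0.49\,x,\tfrac18\}\leq O(\tfrac1n).
  \]
  The left hand side is at least $0.07\,x$. To see this, use the first entry
  of the minimum for $x\leq\frac12$ and the second one for
  $\frac12\leq x\leq\frac35$. Thus $\deg F=O(1)$.

  \textbf{2nd Step:} \emph{$C$ has a component of multiplicity one and degree
  at least $\frac34nd-O(1)$.}

  We keep the decomposition of the first step. By \eqref{eq:upper} we have
  $\omega(Z,F)=O(n)$, so that $3\mu\leq\delta(R)-\delta+O(n)$ by Lemma
  \ref{lem:local}(b). From \eqref{eq:rough} we get
  $\delta(R)-\delta\leq\mu+O(n)$. Together these give
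  \begin{equation}\label{eq:deltaR}
    \delta(R)\leq\delta+O(n)\leq\tfrac3{16}dn^2+O(n).
  \end{equation}

  If $A\leq R$ is a subcurve of degree $and$, then
  \[
    \delta(R)\geq A\cdot(R-A)\geq dn^2(a-a^2)-O(n).
  \]
  So either $a\leq\frac14+O(\frac1n)$ or $a\geq\frac34-O(\frac1n)$. If all
  components of $R$ were of the first kind, then by adding them one at a time
  we would find a subcurve of neither kind. Hence there is a component $C'$
  of the second kind.

  \textbf{3rd Step:} \emph{The rest of $C$ has bounded degree.}

  We now take $R=C'$ and $F=C-C'$. Then $y\leq x\leq\frac14+O(\frac1n)$, and
  \eqref{eq:lower} and \eqref{eq:upper} give
  \[
    x\cdot(0.51-2x)\leq O(\tfrac1n).
  \]
  The second factor is at least $0.01-O(\frac1n)$, so $\deg F=O(1)$.

  It follows that $F$ depends on $O(1)$ parameters and that
  \[
    \tfrac12C'\cdot(C'-K)=\dim|L|-n\deg F+O(1).
  \]
  By \eqref{eq:deltaR} the geometric genus of $C'$ is at least
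  $\frac5{16}dn^2-O(n)$. Lemma \ref{lem:families}(b) now yields
  \eqref{eq:sharp}.
\end{proof}

\section{Broken Curves}\label{sec:broken}

\standing{For the rest of the paper we set $b=\lfloor0.49\,n\rfloor$ and
  $k=bd$. We denote by $\pi$ the genus of a smooth curve in $|H|$.}

For $J\subseteq\{1,\dots,\delta\}$ with $j=\#J\leq k+1$, let
$\Sigma_J\subset\ki_\delta$ be the set of all $(G+C',p_1,\dots,p_\delta)$
such that
\begin{itemize}
\item $C'\in V_{\delta-j}(L-H)$ has the nodes $p_i$, $i\notin J$,
\item $G\in|H|$ is smooth and meets $C'$ transversally in smooth points, and
\item $p_i\in G\cap C'$ for $i\in J$.
\end{itemize}
The projection $\Sigma_J\to\tV_{\delta-j}(L-H)$ is smooth and surjective. The
monodromy on the hyperplane sections of an integral curve is the full
symmetric group (see \cite[Chapter III, \S1]{ACGH85}), so the fibres are
irreducible. Hence
\begin{equation}\label{eq:sigma}
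  \tV_{\delta-j}(L-H)\mbox{ irreducible}\quad\Longrightarrow\quad
  \Sigma_J\mbox{ irreducible.}
\end{equation}

Suppose that $W$ is a zero-dimensional scheme whose residual scheme with
respect to a smooth curve $G\in|H|$ is $\Sing(C')$, with $C'$ as above. From
\[
  0\to\kj_{\Sing(C')}(L-H)\to\kj_W(L)\to\ko_G(L-W\cap G)\to0
\]
and Proposition \ref{prop:vanishing} we get
\begin{equation}\label{eq:horace}
  \length(W\cap G)\leq\deg L-2\pi+1\quad\Longrightarrow\quad
  h^1\big(\kj_W(L)\big)=0 .
\end{equation}
This applies in particular if $\length(W\cap G)\leq k+2$.

\begin{lemma}\label{lem:smoothing}
  The scheme $\ki_\delta$ is smooth along $\Sigma_J$, and $\Sigma_J$ lies in
  the closure of $\tV_\delta(L)$.
\end{lemma}
\begin{proof}
  Smoothness follows from \eqref{eq:smooth} and \eqref{eq:horace} with
  $W=\{p_1,\dots,p_\delta\}$. By \eqref{eq:horace} any further point of
  $G\cap C'$ imposes one more independent condition. So the general nearby
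  point of $\ki_\delta$ smoothes all nodes of $G+C'$ except for the $p_i$. At
  least one node joining $G$ and $C'$ is smoothed, and thus the new curve is
  irreducible.
\end{proof}

\begin{remark}\label{rem:more}
  This proof uses only that $h^1\big(\kj_{\Sing(C')}(L-H)\big)=0$ and that
  $j\leq\deg L-2\pi$. The nodes of the new curve satisfy the same vanishing
  for $L$. We can therefore start with a smooth curve of fixed large degree
  and repeat the construction. This gives curves in $V_\delta(L)$ for all
  $\delta\leq\frac12L^2-O(n)$. Their normalisations degenerate to a connected
  nodal curve which has $G$ as a component. A connected \'etale cover of $S$
  stays connected over $G$, and hence over these normalisations. This
  completes Example \ref{ex:cover}.
\end{remark}

By passing through an ordinary triple point we can move a marked node from
$C'$ to $G\cap C'$. This is an instance of the classical fact that the
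discriminant of an isolated curve singularity is irreducible.

\begin{lemma}\label{lem:triple}
  Let $\#J\leq k$ and $i\notin J$. An irreducible component of $\ki_\delta$
  which meets $\Sigma_J$ also meets $\Sigma_{J\cup\{i\}}$.
\end{lemma}
\begin{proof}
  Call the component $\mathcal V$. Since $\ki_\delta$ is smooth along
  $\Sigma_J$, it contains the whole fibre of $\Sigma_J$ over some curve $C'$
  with ordered nodes.

  Let $G\in|H|$ be a general curve through the node $p_i$ of $C'$. It is
  smooth, it is transversal to both branches at $p_i$, and elsewhere it meets
  $C'$ transversally in smooth points. Choose the $p_l$, $l\in J$, among the
  latter points, and let $z=(G+C',p_1,\dots,p_\delta)$. Moving $G$ away from
  $p_i$ shows that $z\in\mathcal V$.

  The scheme $W$ in \eqref{eq:smooth} for $z$ contains the first
  infinitesimal neighbourhood of $p_i$. Its residual scheme is $\Sing(C')$,
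  and $\length(W\cap G)=\#J+2$. So $\ki_\delta$ is smooth at $z$ by
  \eqref{eq:horace}, and $\mathcal V$ contains a neighbourhood of $z$ in
  $\ki_\delta$.

  The nodes of $C'$ impose independent conditions on $|L-H|$. We can
  therefore deform $C'$ so that the other nodes persist, in a direction which
  does not vanish at $p_i$. The deformed curve meets $G$ transversally in two
  points near $p_i$. Taking one of them as the $i$-th marked point we get
  points of $\Sigma_{J\cup\{i\}}$ arbitrarily close to $z$.
\end{proof}

\section{The Degeneration}\label{sec:degeneration}

\standing{In this section $V$ is an irreducible component of
  $\tV_\delta(L)$, and $X$ is the closure in
  $|L|\times S^\delta\times\Hilb^\delta(S)$ of the set of all
  $\big(C,p_1,\dots,p_\delta,\Sing(C)\big)$ with
  $(C,p_1,\dots,p_\delta)\in V$.}

For a smooth curve $G\in|H|$ we set
\[
  e=h^0\big(\ko_G(L)\big)=\dim|L|-\dim|L-H|=nd+O(1).
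\]

\begin{lemma}\label{lem:start}
  For a general $G\in|H|$ there is a point
  $(C_0,p_1^0,\dots,p^0_\delta,Z_0)\in X$ such that $C_0$ contains $G$, the
  scheme $Z_0$ is spread, and $Z_0\cap G$ is reduced of length at most $k$.
\end{lemma}
\begin{proof}
  Let $(C,p_1,\dots,p_\delta)\in V$ be general. By Proposition
  \ref{prop:general} any $t$ of the $p_i$ are general points. We set
  \[
    \delta_1=\min\big\{\delta,\lfloor\tfrac1{16}L^2\rfloor\big\},\qquad
    T=\{p_1,\dots,p_{\delta_1}\},\qquad
    U=\{p_{\delta_1+1},\dots,p_\delta\}.
  \]

  We first construct a smooth curve through $T$. For $p\in T$ divide
  $T\setminus\{p\}$ into a set $T_1$ of at most $t-1$ points and a set $T_2$
  of at most $\frac3{176}L^2+1$ points. This is possible since
  $\frac1{22}+\frac3{176}=\frac1{16}$. Each set $T_i\cup\{p\}$ consists of
  general points, and
  \[
    \tfrac12\cdot0.302^2>\tfrac1{22},\qquad
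    \tfrac12\cdot0.186^2>\tfrac3{176}.
  \]
  So there are curves in $\big|\lfloor0.302\,n\rfloor H\big|$ and
  $\big|\lfloor0.186\,n\rfloor H\big|$ which contain $T_1$ and $T_2$
  respectively, but not $p$. Since $0.488\,n\leq b-2$, the set $T$ imposes
  independent conditions on $|(b-2)H|$. Hence $\kj_T$ is $(b-1)$-regular, and
  $\kj_T\big((b-1)H\big)$ is globally generated. It follows that the general
  curve $B\in|\kj_T(bH)|$ is smooth and irreducible and misses $U$.

  Consider the points of $V$ whose last $\delta-\delta_1$ nodes are the given
  ones and whose first $\delta_1$ nodes lie on $B$. Let $\Theta$ be an
  irreducible component of this set through $(C,p_1,\dots,p_\delta)$. Then
  \[
    \dim\Theta\geq\dim V-2(\delta-\delta_1)-\delta_1
    =\dim|L|-3\delta+\delta_1 .
  \]
  If $\delta_1=\delta$, this is at least $\frac38L^2-O(n)$. Otherwise it is
  at least $3cn-O(n)$, by \eqref{eq:range}. In both cases $\dim\Theta\geq e$.

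  Let $G\in|H|$ be smooth, transversal to $B$ and disjoint from $U$. The map
  $\Theta\to|L|$ has finite fibres, so the closure of its image meets the
  linear subspace $G+|L-H|$, which has codimension $e$. Thus the closure of
  $\Theta$ in $X$ contains a point $(C_0,p^0_1,\dots,p^0_\delta,Z_0)$ with
  $G\subset C_0$. Here $Z_0$ is the disjoint union of $U$ and of a divisor
  $Z_B$ of degree $\delta_1$ on $B$. In particular $Z_0$ is curvilinear, and
  $Z_0\cap G$ is reduced of length at most $G\cdot B=k$.

  It remains to verify \eqref{eq:spread}. A curve $F$ with
  $\deg F_\red\leq0.3\,nd$ does not contain $B$, so that
  \[
    \omega(Z_B,F)\leq\min\{F\cdot B,2\delta_1\}
    \leq\min\big\{0.49\,n\deg F,\tfrac18L^2\big\}.
  \]
  Moreover, $\varphi(\deg F_\red)+1\leq0.045\,dn^2+O(n)\leq t$. As any $t$
  points of $U$ are general, $F$ contains at most $\varphi(\deg F_\red)$ of
  them. Each of these contributes at most two to $\omega(Z_0,F)$.
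\end{proof}

We know nothing else about the curve $C_0$, and it may well be non-reduced.
But we can deform it inside $X$.

\begin{proposition}\label{prop:broken}
  The closure of $V$ in $\ki_\delta$ meets $\Sigma_J$ for some $J$ with
  $\#J\leq k$.
\end{proposition}
\begin{proof}
  Choose $G$ and a point of $X$ as in Lemma \ref{lem:start}. The varieties
  $V_{\delta'}(L-H)$ with $\delta'\leq\delta$ have finitely many components
  altogether. We may therefore assume that $G$ meets the general member of
  each of them transversally in smooth points.

  Let $j=\length(Z_0\cap G)\leq k$, and choose a set $J$ of $j$ indices such
  that $Z_0\cap G=\{p_i^0\;|\;i\in J\}$. Since $2j\leq0.98\,nd$, the line
  bundle $\ko_G\big(L-2\sum_{i\in J}p_i^0\big)$ is non-special. For general
  points $q_1,\dots,q_{e-2j}\in G$ we thus have
  \begin{equation}\label{eq:force}
    H^0\Big(\ko_G\big(L-2\textstyle\sum_{i\in J}p_i^0-\sum_lq_l\big)\Big)=0 .
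  \end{equation}

  The conditions $p_i\in G$ for $i\in J$ and $q_l\in C$ for all $l$ are given
  locally by $e-j$ equations on $X$. Let $X'$ be an irreducible component of
  their zero set through our point. Then
  \begin{equation}\label{eq:dimY}
    \dim X'\geq\dim|L|-\delta-(e-j)=\dim|L-H|-(\delta-j).
  \end{equation}
  Take a general point $(C,p_1,\dots,p_\delta,Z)\in X'$ close to the given
  one. By Lemma \ref{lem:open} the scheme $Z$ is spread, and $C$ is double
  along $Z$. By semicontinuity $Z\cap G$ consists of the $j$ reduced points
  $p_i$, $i\in J$, and \eqref{eq:force} holds for these points as well. Hence
  $C$ contains $G$. Note also that $w_{p_i}(G)=1$ for $i\in J$, so that
  $\omega(Z,G)=j$.

  The projection $X'\to|L|\times\Hilb^\delta(S)$ is finite. We apply
  Proposition \ref{prop:components} to the part $Y$ of its image where the
  scheme is curvilinear. This gives $C=G+F'+C'$ with $C'$ integral and
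  $\deg F'=O(1)$. By Lemma \ref{lem:local}(a) and \eqref{eq:spread},
  \[
    \delta+\mu-\delta(C')\leq\omega(Z,G)+\omega(Z,F')
    \leq j+0.49\,n\deg F'+O(1).
  \]
  Inserting this in \eqref{eq:sharp} we find
  \[
    \dim Y\leq\dim|L-H|-(\delta-j)-0.51\,n\deg F'+O(1).
  \]
  In view of \eqref{eq:dimY} we must have $F'=0$, so $C=G+C'$.

  Set $s=\delta(C')-(\delta-j)$. Lemma \ref{lem:local}(c) shows that
  $s\geq2\mu$, while \eqref{eq:sharp} and \eqref{eq:dimY} show that
  $s-\mu\leq O(1)$. Hence $s=O(1)$.

  Let $Z'$ be the residual scheme of $Z$ with respect to $G$. It is
  curvilinear of length $\delta-j$, and $C'$ is double along it. Indeed, at a
  point of $Z\cap G$ we can choose coordinates with $G=\{x=0\}$ and
  $\kj_Z=\langle y,x^\ell\rangle$, and then
  \[
    \langle y,x^\ell\rangle^2:x
    =\langle y^2,yx^{\ell-1},x^{2\ell-1}\rangle
    \subseteq\langle y,x^{\ell-1}\rangle^2 .
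  \]
  By Lemma \ref{lem:double}(b) the conductor scheme $W$ of $C'$ contains
  $Z'$, and the two lengths differ by $s=O(1)$. Proposition
  \ref{prop:vanishing} gives $h^1\big(\kj_W(L-H)\big)=0$. Let
  $Y'\subset|L-H|$ be the family of the curves $C'$. Its tangent vectors at
  $C'$ vanish on $W$, and therefore
  \[
    \dim Y=\dim Y'+\mu\leq\dim|L-H|-(\delta-j)-s+\mu .
  \]
  Together with \eqref{eq:dimY} and $s\geq2\mu$ this forces $s=\mu=0$. Thus
  $W=Z'$ and
  \begin{equation}\label{eq:dimYprime}
    \dim Y'=\dim|L-H|-(\delta-j).
  \end{equation}

  By Lemma \ref{lem:local}(d) the curve $C'$ has only double points. Suppose
  that one of them has the equation $y^2=x^{h+1}$ with $h\geq2$. Then
  $\langle y,x^h\rangle$ is strictly smaller than the adjoint ideal
  $\langle y,x^{\lceil h/2\rceil}\rangle$. So the tangent vectors to $Y'$
  vanish on a scheme of length $\delta-j+1$ which contains $Z'$. By
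  Proposition \ref{prop:vanishing} this scheme imposes independent conditions
  on $|L-H|$, in contradiction to \eqref{eq:dimYprime}.

  Hence $C'$ is nodal with $\Sing(C')=Z'$. By \eqref{eq:dimYprime} it is a
  general member of a component of $V_{\delta-j}(L-H)$, so it meets $G$
  transversally in smooth points. This means that
  $(C,p_1,\dots,p_\delta)\in\Sigma_J$.
\end{proof}

\section{The Severi Variety is Irreducible}\label{sec:irreducible}

We can now put the pieces together.

\begin{theorem}\label{thm:ordered}
  If $c$ is sufficiently large and \eqref{eq:range} holds, then
  $\tV_\delta(L)$ is non-empty and irreducible.
\end{theorem}
\begin{proof}
  We use induction on $n$. For small $n$ no $\delta$ satisfies
  \eqref{eq:range}. For large $n$ we have
  \[
    \tfrac3{16}L^2-\tfrac3{16}(L-H)^2=\tfrac38nd+O(1)\leq k .
  \]
  So $\tV_{\delta-j}(L-H)$ is non-empty and irreducible whenever
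  $k\leq j\leq\delta$. It is also non-empty for $j=\delta$, by Bertini's
  Theorem. Lemma \ref{lem:smoothing} with $\#J=\min\{\delta,k\}$ thus shows
  that $\tV_\delta(L)\neq\emptyset$.

  \textbf{1st Case:} $\delta\leq t$. By Proposition \ref{prop:general} every
  component of $\tV_\delta(L)$ dominates $S^\delta$. Over a dense open subset
  of $S^\delta$ the map $\alpha$ is a projective bundle, so there is only one
  such component.

  \textbf{2nd Case:} $\delta>t$. Then $\delta\geq k+1$. By \eqref{eq:sigma}
  the set $\Sigma_J$ is non-empty and irreducible if $\#J$ is $k$ or $k+1$.
  By Lemma \ref{lem:smoothing} it meets exactly one irreducible component
  $\mathcal V_J$ of $\ki_\delta$. Lemma \ref{lem:triple} gives
  $\mathcal V_J=\mathcal V_{J\cup\{i\}}$ for $\#J=k$ and $i\notin J$. Any two
  sets of $k$ indices are connected by exchanging one index at a time, so all
  the $\mathcal V_J$ are one and the same component $\mathcal V$.

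  Now let $V$ be any component of $\tV_\delta(L)$. Its closure is a component
  of $\ki_\delta$. By Proposition \ref{prop:broken} and repeated use of Lemma
  \ref{lem:triple} it meets some $\Sigma_J$ with $\#J=k$. Hence the closure
  of $V$ is $\mathcal V$.
\end{proof}

Smoothness and the dimension of $V_\delta(L)$ were established in Section
\ref{sec:vanishing}, so Theorem \ref{thm:main} follows.

\end{document}
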